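\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bN}{\mathbf{N}}

\title{Total disconnectedness of super-Brownian motion at all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The closed support of super-Brownian motion in dimension $d\geq4$ is shown to be totally disconnected at all positive times simultaneously. Moreover, its exact modulus of disconnectedness is found, together with the Hausdorff dimension of the times at which this modulus is exceeded. In dimension three, total disconnectedness at all times is reduced to the still open case of one fixed time.
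\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the closed support $S_t$ of super-Brownian motion, the continuous process $(X_t)_{t\geq0}$ of finite measures on $\R^d$ that solves the martingale problem
\begin{equation}\label{eq:MP}
 X_t(\phi)=\mu(\phi)+\frac12\int_0^tX_s(\Delta\phi)\dd s+M_t(\phi),\qquad
 \langle M(\phi)\rangle_t=\int_0^tX_s(\phi^2)\dd s,
\end{equation}
for $\phi\in C_b^2(\R^d)$. For $d\geq4$ we prove that, almost surely, $S_t$ is totally disconnected for every $t>0$. The result is quantitative. At a fixed time before extinction, the greatest distance that can be covered in $S_t$ by steps shorter than $\epsilon$ is asymptotic to $\kappa\,\epsilon\log(1/\epsilon)$, where $\kappa$ depends only on $d$. Exceptional times can double this distance, but they can do no more.

The question whether $S_t$ is totally disconnected goes back to Dawson, see \cite{PS24}. For $d\geq3$ and fixed $t$, Tribe~\cite{Tribe91} showed that the component of $X_t$-almost every point is a singleton, and Abraham~\cite{Abraham95} gave another proof by means of the Brownian snake. Perkins proved that $S_t$ is almost surely totally disconnected if $d\geq4$ and $t$ is fixed, see \cite{Perkins95} and \cite[Section~III.6]{Perkins02}. Other branching mechanisms were considered by Delmas~\cite{Delmas99}. For $d=2,3$ the problem is unsolved, although Perkins and S\'enizergues~\cite{PS24} obtained answers for a related class of random measures.

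Several properties of the support are known to hold at all times simultaneously. Examples are its one-sided modulus of continuity~\cite{DIP89} and, for $d\geq3$, its Hausdorff measure function~\cite{Perkins89}. For total disconnectedness the situation is different. The fixed-time proof rests on the fact that the descendants of distinct ancestors occupy disjoint sets. This persists at all times if $d\geq6$, whereas independent super-Brownian motions do collide if $d\leq5$, see Barlow, Evans and Perkins~\cite{BEP91}. To the best of our knowledge, it has remained open whether such collisions create a nontrivial component at exceptional times for $d=4,5$. The modulus of disconnectedness appears to be new for every $d\geq4$, even at a fixed time.

The main difficulty is that the fixed-time theorem is qualitative, while the exclusion of exceptional times calls for a strong rate of decay. We show that the qualitative statement improves itself to exponential decay. To this end, a long chain is sampled along a binary tree of well separated balls. This device comes from the percolation theory of random interlacements and of the Gaussian free field, see Sznitman~\cite{Sznitman12} and R\'ath~\cite{Rath15}. Scales whose ratios tend to two were used there by Popov and Teixeira~\cite{PT15} and by Goswami, Rodriguez and Severo~\cite{GRS22}. In our setting, each sampled ball has to be visited either by many families or by an atypical one, and a single exponential moment controls both possibilities. The exact constant needs a second argument, which shows that long chains can be produced at the optimal cost by comparatively young families. The resulting set of exceptional times is analogous to the fast times of Brownian motion found by Orey and Taylor~\cite{OT74}.

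\medskip

\noindent\textbf{Organization of the paper:} The results are stated in Section~\ref{sec:main}. In Section~\ref{sec:proof} they are derived from four propositions, which are proved in Sections~\ref{sec:step1}--\ref{sec:step4}.

\section{Main results}\label{sec:main}

Let $\mu\neq0$ be a finite measure on $\R^d$. We write $\P_\mu$ for the law of the solution to~\eqref{eq:MP}, $(\mathcal F_t)$ for its filtration and $\zeta:=\inf\{t:X_t=0\}$ for its extinction time. The canonical measure $\N_x$ is the $\sigma$-finite measure describing the descendants of a single ancestor at $x$, see \cite[Section~II.7]{Perkins02}. Our only topological input is the following.

\begin{assumption}\label{ass}
The dimension satisfies $d\geq3$, and $S_1$ is totally disconnected $\N_0$-almost everywhere.
\end{assumption}

\begin{remark}
Assumption~\ref{ass} holds for every $d\geq4$. Indeed, in these dimensions $S_1$ is totally disconnected $\P_{\delta_0}$-almost surely by Perkins' theorem \cite[Section~III.6]{Perkins02}. Moreover, with positive probability $X_1$ consists of exactly one cluster, whose law is $\N_0(X_1\in\cdot\mid X_1\neq0)$.
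\end{remark}

An \emph{$\epsilon$-chain} in $F\subset\R^d$ is a finite sequence $x_0,\dots,x_n\in F$ with $|x_i-x_{i-1}|<\epsilon$ for all $i$. We set
\[
 \ell(F,\epsilon):=\sup\{|x_n-x_0|: x_0,\dots,x_n\text{ is an $\epsilon$-chain in }F\},
 \qquad \varphi(\epsilon):=\epsilon\log(1/\epsilon),
\]
with $\ell(\emptyset,\epsilon):=0$. A compact set $F$ is totally disconnected if and only if $\ell(F,\epsilon)\to0$ as $\epsilon\to0$. This is because any two points of a connected set are joined by $\epsilon$-chains, and a Hausdorff limit of $\epsilon$-chains with $\epsilon\to0$ is connected.

Our main theorem determines the speed of this convergence for the support.

\begin{theorem}\label{thm:main}
Let $d\geq4$. There is a constant $\kappa=\kappa(d)\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(i)] $\P_\mu$-almost surely, for all $t\in(0,\zeta)$,
\[
 \kappa\leq\liminf_{\epsilon\to0}\frac{\ell(S_t,\epsilon)}{\varphi(\epsilon)}
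 \leq\limsup_{\epsilon\to0}\frac{\ell(S_t,\epsilon)}{\varphi(\epsilon)}\leq2\kappa .
\]
\item[(ii)] For each fixed $t>0$, one has $\ell(S_t,\epsilon)/\varphi(\epsilon)\to\kappa$, $\P_\mu$-almost surely on $\{t<\zeta\}$.
\item[(iii)] $\P_\mu$-almost surely, for all $c\in[\kappa,2\kappa]$, the set
\[
 E_c:=\Big\{t\in(0,\zeta):\limsup_{\epsilon\to0}\ell(S_t,\epsilon)/\varphi(\epsilon)\geq c\Big\}
\]
is dense in $(0,\zeta)$ and has Hausdorff dimension $2-c/\kappa$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Let $d\geq4$. Then, $\P_\mu$-almost surely, $S_t$ is totally disconnected for all $t>0$.
\end{corollary}

\begin{proof}
Each component of $S_t$ has diameter at most $\ell(S_t,\epsilon)$. This tends to zero for $t<\zeta$ by Theorem~\ref{thm:main}~(i), and $S_t$ is empty for $t\geq\zeta$.
\end{proof}

We do not decide whether Assumption~\ref{ass} holds for $d=3$, and our method says nothing about $d=2$. For $d=3$ we obtain a dichotomy.

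\begin{theorem}\label{thm:three}
Let $d=3$. If Assumption~\ref{ass} holds, then, $\P_\mu$-almost surely, for all $t>0$ and $\gamma>1$,
\[
 \ell(S_t,\epsilon)=o\big(\epsilon\log^\gamma(1/\epsilon)\big)\quad\text{as }\epsilon\to0.
\]
In particular, $S_t$ is then totally disconnected for all $t>0$. If Assumption~\ref{ass} fails, then, for each fixed $t>0$, the set $S_t$ has a nontrivial component $\P_\mu$-almost surely on $\{t<\zeta\}$.
\end{theorem}

We denote by $B(x,r)$ an open Euclidean ball, by $p_t$ the Brownian transition density in any dimension and by $P_t$ the corresponding semigroup. We put $\bN:=\int_{\R^d}\N_x\dd x$. The symbol $\lesssim$ means an inequality up to a constant, which may depend on $d$ and on parameters that have been fixed. The next lemma collects the known facts that will be used.

\begin{lemma}\label{lem:facts}
Super-Brownian motion has the following properties.
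\begin{enumerate}
\item[(i)] The measures $\N_x$ are covariant under translations and rotations, and
\[
 \N_x(X_t\neq0)=2/t,\qquad \N_x[X_t(f)]=P_tf(x),\qquad \N_x[X_t(1)^2]=t.
\]
For $r>0$, the image of $\N_0$ under $X\mapsto(r^{-2}X_{r^2t}(r\,\cdot))_{t\geq0}$ is $r^{-2}\N_0$.
\item[(ii)] Under $\P_\mu$ and $\N_x$, for $s>0$, the conditional law of $X_{s+\cdot}$ given $\mathcal F_s$ is $\P_{X_s}$. Under $\P_\nu$, the measure $X_t$ is distributed as the sum of the atoms of a Poisson measure with intensity $\int\nu(\mathrm dy)\,\N_y(X_t\in\cdot\,,X_t\neq0)$.
\item[(iii)] $\N_0(S_1\not\subset B(0,r))\lesssim e^{-r^2/4}$ for $r>0$.
\item[(iv)] If $f\geq0$ is bounded and $\int_0^\infty\|P_sf\|_\infty\dd s\leq1$, then $\bN[e^{X_t(f)}-1]\leq2\int f\dd x$ for all $t>0$.
\item[(v)] For $F\geq0$ on $(\R^d)^j$, one has $\bN[X_t^{\otimes j}(F)]=\int Fk_j^t\dd x$, where $k_1^t=1$ and
\begin{equation}\label{eq:moments}
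 k_j^t(x)=\sum_{1\leq i<l\leq j}\int_0^t\int_{(\R^d)^{j-1}}p_s(x-\iota_{il}y)\,k_{j-1}^{t-s}(y)\dd y\dd s .
\end{equation}
Here $\iota_{il}y$ is obtained from $y$ by inserting a copy of $y_i$ in position $l$.
\item[(vi)] $\P_\mu$-almost surely, $S_t$ is compact for all $t>0$. Moreover, there is a random $h_0>0$ such that, for all $s\geq0$ and $0<h<h_0$, every point of $S_{s+h}$ lies within distance $3\sqrt{h\log(1/h)}$ of $S_s$.
\item[(vii)] For $a>0$ and finite measures $\mu,\nu\neq0$, the laws of $(X_t)_{t\geq a}$ under $\P_\mu$ and $\P_\nu$ are equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii), see \cite[Sections~II.5 and~II.7]{Perkins02}. Parts (iii) and (vi) are contained in \cite{DIP89}, see also \cite[Section~III.1]{Perkins02}. Under the hypothesis of (iv), \cite[Lemma~III.3.6]{Perkins02} bounds the $\P_{\delta_x}$-expectation of $e^{X_t(f)}$ by $e^{2P_tf(x)}$. By (ii), this means $\N_x[e^{X_t(f)}-1]\leq2P_tf(x)$, and we integrate over $x$. Part (v) is Dynkin's moment formula~\cite{Dynkin88}, decomposed at the last branching time. Part (vii) is due to Evans and Perkins~\cite{EP91}.
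\end{proof}

We call the atoms in (ii), and also their supports, \emph{clusters of age $t$}, and we call $y$ the \emph{root} of the cluster. The underlying space is enlarged whenever clusters are needed.

\section{Proof of the main results}\label{sec:proof}

Let $A(R)$ be the family of compact sets containing a $1$-chain from $B(0,1)$ to the complement of $B(0,R)$. The central object is the connectivity function
\[
 I_T(R):=\bN(S_T\in A(R)),\qquad T>0,\ R\geq1 .
\]
If $\ell(F,1)>R+1$, then $x+F\in A(R)$ for all $x$ in some ball of radius one. Therefore
\begin{equation}\label{eq:ell-I}
 \N_0(\ell(S_T,1)>R+1)\lesssim I_T(R).
\end{equation}
Steps~1--4 identify the exponential rate of $I_T(R)$, and Steps~5--6 convert it into almost sure statements.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step~1:} By Proposition~\ref{prop:step1}, a chain covering a large distance contains subchains of unit size in proportionally many well spread balls. The number of possible configurations of these balls is at most exponential.

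\emph{Step~2:} Combining this with Assumption~\ref{ass}, Proposition~\ref{prop:step2} shows that
\begin{equation}\label{eq:theta}
 \theta:=\liminf_{R\to\infty}\Big(-\frac1R\log\sup_{T\geq R}I_T(R)\Big)>0 .
\end{equation}

\emph{Step~3:} Proposition~\ref{prop:step3} allows us to restrict the supremum in~\eqref{eq:theta} to ages $T\leq e^{\eta R}$, for any $\eta>0$.

\emph{Step~4:} Chains in such young clusters can be concatenated. Proposition~\ref{prop:step4} yields $\theta<\infty$ and, for every $\theta_+>\theta$ and all large $R$, a time $T(R)\in(0,R^3]$ with
\begin{equation}\label{eq:lower}
 \N_0(\ell(S_{T(R)},1)>R)\geq e^{-\theta_+R}.
\end{equation}
We define $\kappa:=2/\theta$.

\emph{Step~5:} We now treat deterministic times. Let $\Q$ be the law of $(X_{1+t})_{t\geq0}$ under $\N_0(\cdot\mid X_1\neq0)$. It is a mixture of the laws $\P_\nu$, $\nu\neq0$. By scaling and~\eqref{eq:ell-I},
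\begin{equation}\label{eq:scale}
 \Q(\ell(S_t,\epsilon)>R\epsilon)\lesssim\epsilon^{-2}I_{(1+t)/\epsilon^2}(R-1),\qquad t\geq0,\ R\geq2.
\end{equation}
Fix $c>0$ and $0<\theta_-<\theta<\theta_+$. For large $n$ put
\[
 \epsilon_n:=e^{-\sqrt n},\qquad h_n:=\epsilon_n^2/n,\qquad \tau_n:=\epsilon_n^2\,T(c\sqrt n).
\]
All positive powers of $\epsilon_n$ are summable, $h_n=\epsilon_n^{2+o(1)}$ and $\tau_n\leq\epsilon_n^{2+o(1)}$. Call a time $s$ \emph{$(c,n)$-long} if $\ell(S_s,\epsilon_n)>c\varphi(\epsilon_n)$. For large $n$ and all $s\geq0$ we have
\begin{align}
 \Q(s\text{ is $(c,n)$-long})&\leq\epsilon_n^{c\theta_--2},\label{eq:up}\\
 \Q(s+\tau_n\text{ is not $(c,n)$-long}\mid\mathcal F_s)&\leq\exp\big(-X_s(1)\,\epsilon_n^{c\theta_+-2}\big).\label{eq:low}
\end{align}
The first bound follows from~\eqref{eq:theta} and~\eqref{eq:scale}. For the second, consider the clusters $F$ of age $\tau_n$ with $\ell(F,\epsilon_n)>c\varphi(\epsilon_n)$. Their number is conditionally Poisson, with mean at least $X_s(1)\epsilon_n^{c\theta_+-2}$ by~\eqref{eq:lower} and scaling.

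Fix $0<a<b$, and let $N_n$ be the number of $(c,n)$-long times in $[a,b]\cap h_n\Z$. Each of the following statements holds $\Q$-almost surely.
\begin{enumerate}
\item[(A)] If $\beta\geq0$ and $\beta>2-c/\kappa$, then $\sum_nN_nh_n^\beta<\infty$.
\item[(B)] If $c>\kappa$, a given time $t>0$ is $(c,n)$-long for only finitely many $n$.
\item[(C)] If $c<\kappa$ and $b<\zeta$, then for large $n$ all times in $[a,b]\cap h_n\Z$ are $(c,n)$-long.
\item[(D)] If $0<\beta<\min(1,2-c/\kappa)$ and $b<\zeta$, then for large $n$ every subinterval of $[a,b]$ of length $h_n^\beta$ contains a $(c,n)$-long time from $\tau_n\Z$.
\end{enumerate}
In each case $\theta_\pm$ are chosen sufficiently close to $\theta$. By~\eqref{eq:up}, the $n$-th term in (A) has expectation at most $\epsilon_n^{2\beta+c\theta_--4+o(1)}$, which is summable. Statement (B) follows from~\eqref{eq:up} and the Borel--Cantelli lemma.

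For (C) and (D), it suffices to work on the event $\{\inf_{s\leq b}X_s(1)\geq m\}$ with $m>0$. By~\eqref{eq:low}, the probability of this event together with a failure of (C) at stage $n$ is at most of order $h_n^{-1}\exp(-m\epsilon_n^{c\theta_+-2})$. For (D), we check $O(h_n^{-\beta})$ consecutive intervals of length $h_n^\beta/3$. Each contains at least $\epsilon_n^{2\beta-2+o(1)}$ points of $\tau_n\Z$. Successive conditioning in~\eqref{eq:low} bounds the corresponding probability for one interval by $\exp(-m\epsilon_n^{2\beta+c\theta_+-4+o(1)})$. The Borel--Cantelli lemma applies in both cases.

Each of (A)--(D) concerns countably many deterministic times bounded away from zero. By Lemma~\ref{lem:facts}~(vii), they therefore hold $\P_\mu$-almost surely as well, simultaneously for all rational $a,b,c,\beta$.

\emph{Step~6:} It remains to interpolate. Put $e_n:=6\sqrt{h_n\log(1/h_n)}$, so that $e_n=o(\epsilon_n)$. By Lemma~\ref{lem:facts}~(vi), for large $n$ we can move each point of a chain in $S_t$ by at most $e_n/2$ to obtain
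\begin{equation}\label{eq:interp}
 \ell(S_t,\epsilon)\leq\ell(S_s,\epsilon+e_n)+e_n,\qquad 0<s\leq t\leq s+h_n,\ \epsilon>0 .
\end{equation}
Since $\ell$ is monotone in $\epsilon$ and $\epsilon_{n+1}/\epsilon_n\to1$, the upper and lower limits in the theorem may be computed along any of the sequences $\epsilon_n$, $\epsilon_n-e_n$ and $\epsilon_n+e_n$.

Let $c'>c$ and $t\in E_{c'}\cap(a,b)$, where $E_{c'}$ is defined as in (iii) for any $c'>0$. By~\eqref{eq:interp} with $\epsilon=\epsilon_n-e_n$, the last point of $h_n\Z$ not exceeding $t$ is $(c,n)$-long for infinitely many $n$. For $c>2\kappa$ this contradicts (A) with $\beta=0$, which proves the upper bound in (i). In general, it shows that $E_{c'}\cap(a,b)$ is covered infinitely often by the intervals $[s,s+h_n]$ with $s$ counted by $N_n$. Hence (A) gives $\dim E_{c'}\leq2-c'/\kappa$ for $c'\in[\kappa,2\kappa]$.

The lower bound in (i) follows from (C), by applying~\eqref{eq:interp} to $t$ and the next point of $h_n\Z$. Together with (B), this proves (ii).

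Finally, let $U_{c,n}$ be the union of the intervals $(s-h_n,s)$ over all $(c,n)$-long times $s$. By~\eqref{eq:interp},
\[
 (0,\zeta)\cap\limsup_{n\to\infty}U_{c,n}\subset E_c.
\]
For rational $c<2\kappa$, the open sets $\bigcup_{n\geq n_0}U_{c,n}$ are dense in $(0,\zeta)$ by (D). Baire's theorem shows that $E_{2\kappa}$ is dense.

For the dimension we use the mass transference principle~\cite{BV06} in the following form. Let $r_i\to0$ and $\beta'\in(0,1)$, and suppose that every point of some nondegenerate interval lies in infinitely many balls $B(x_i,r_i^{\beta'})\subset\R$. Then $\limsup_iB(x_i,r_i)$ has Hausdorff dimension at least $\beta'$. This applies, with any $\beta'<\beta$, to the intervals $(s-h_n,s)$ provided by (D). Thus $\dim E_c\geq2-c/\kappa$ for rational $c\in(\kappa,2\kappa)$, and by monotonicity for all $c\in[\kappa,2\kappa]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
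Suppose that Assumption~\ref{ass} holds, and let $1<\gamma'<\gamma$. Choose $\alpha\in(1/2,1)$ with $\alpha\gamma'>1$. Inequality~\eqref{eq:scale} is valid in every dimension. Together with Proposition~\ref{prop:step2}, it shows that
\[
 \sup_{t\geq0}\Q\big(\ell(S_t,\epsilon)>\epsilon\log^{\gamma'}(1/\epsilon)\big)
\]
decays faster than any power of $\epsilon$. By the Borel--Cantelli lemma and Lemma~\ref{lem:facts}~(vii), $\P_\mu$-almost surely $\ell(S_s,\epsilon_n)\leq\epsilon_n\log^{\gamma'}(1/\epsilon_n)$ for all large $n$ and all $s\in[a,b]\cap h_n\Z$. The first claim now follows from~\eqref{eq:interp}.

Suppose instead that $q:=\N_0(S_1\text{ is not totally disconnected})>0$. By scaling and the decomposition into clusters of age $h<t$,
\[
 \P_\mu\big(S_t\text{ is totally disconnected},\,X_{t-h}(1)\geq m\big)\leq e^{-mq/h}.
\]
Letting $h\to0$ and then $m\to0$ gives the second claim.
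\end{proof}

\section{Step~1: Coarse graining of chains}\label{sec:step1}

This section is deterministic. It adapts the binary tree construction of \cite{Sznitman12,Rath15,GRS22}. We fix an exponent $\alpha$ and scales $(r_k)_{k\geq0}$ as follows:
\begin{align*}
 \alpha&:=3/2,& r_k&:=2^k(2-2^{-k/3}),&&\text{if }d\geq4,\\
 \alpha&\in(1/2,1)\text{ arbitrary},& r_k&:=2^{k/\alpha},&&\text{if }d=3.
\end{align*}
In both cases
\begin{equation}\label{eq:scales}
 \alpha<\min(2,d-2),\qquad r_0=1,\qquad r_k\leq4r_{k-1},\qquad r_k-2r_{k-1}\gtrsim2^{k/\alpha}.
\end{equation}
We also put $b_d:=3+\sqrt d$.

\begin{proposition}\label{prop:step1}
There is a constant $C_0$ such that, for each $n\geq0$, there is a set $\mathcal Z_n$ of at most $e^{C_02^n}$ vectors $z=(z_1,\dots,z_{2^n})\in(\Z^d)^{2^n}$ with the following properties.
\begin{enumerate}
\item[(i)] $\#\{i:|z_i-x|\leq r\}\leq C_0r^\alpha$ for all $z\in\mathcal Z_n$, $x\in\R^d$ and $r\geq1$.
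\item[(ii)] Let $\delta\leq1$, and let $F$ contain a $\delta$-chain from $B(0,1)$ to the complement of $B(0,r_n+1)$. Then there is $z\in\mathcal Z_n$ such that $\ell(F\cap B(z_i,b_d),\delta)\geq1$ for all $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{$k$-arc} is a continuous path stopped when it first reaches distance $r_k$ from its starting point. For $k\geq1$ it has two children: its initial $(k-1)$-arc, and the initial $(k-1)$-arc of its time reversal. Both are subpaths of their parent, and their distance is at least $r_k-2r_{k-1}$. An $n$-arc thus generates a binary tree whose $2^n$ leaves are $0$-arcs.

We label each $k$-arc by its starting point, rounded down coordinatewise to $r_k\Z^d$. Let $\mathcal Z_n$ consist of the vectors of leaf labels of all $n$-arcs starting in $B(0,1)$. The label of the root takes boundedly many values. The label of a child of a $k$-arc lies in $r_{k-1}\Z^d$, within distance $(1+2\sqrt d)r_k$ of the parent's label. By~\eqref{eq:scales}, it takes boundedly many values once the parent's label is known. The tree has fewer than $2^{n+1}$ vertices, which gives the bound on $\#\mathcal Z_n$.

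Suppose that two leaves have labels within distance $r\geq1$ of $x$, and that their last common ancestor is a $k$-arc. Then $r_k-2r_{k-1}\leq2r+2\sqrt d$, and so $2^k\lesssim r^\alpha$. Hence all such leaves descend from one vertex which has $O(r^\alpha)$ leaves. This proves (i).

For (ii), interpolate the chain linearly and take the initial $n$-arc of the resulting path. The $i$-th leaf is covered by consecutive segments of this path, each of which meets the leaf. Their endpoints form a $\delta$-chain in $F\cap B(z_i,b_d)$. The convex hull of this chain contains the leaf, so two of its points are at distance at least one.
\end{proof}

\section{Step~2: Decay of the connectivity function}\label{sec:step2}

We first need a quantitative version of the fact that a finite union of totally disconnected compact sets is totally disconnected. The argument is familiar from metric dimension theory, cf.~\cite{LS05}. What matters here is that the bound does not depend on the relative position of the sets, so that clusters are allowed to collide.

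\begin{lemma}\label{lem:union}
If $F,G\subset\R^d$ and $\ell(F,\delta)\leq a$, then $\ell(F\cup G,\delta)\leq\ell(G,a+2\delta)+2a+2\delta$.
\end{lemma}

\begin{proof}
Consider a $\delta$-chain in $F\cup G$. Any run of consecutive points outside $G$ lies in $F$, so its endpoints are at distance at most $a$. If the chain avoids $G$, we are done. Otherwise, its points in $G$ form an $(a+2\delta)$-chain. The endpoints of that chain are within distance $a+\delta$ of the respective original endpoints.
\end{proof}

\begin{lemma}\label{lem:green}
For $z\in\mathcal Z_n$ let $g_z(y):=\sum_ie^{-|y-z_i|}$. Then, uniformly in $n$ and $z$,
\[
 \int g_z\dd y\lesssim2^n\qquad\text{and}\qquad\int_0^\infty\|P_tg_z\|_\infty\dd t\lesssim1 .
\]
\end{lemma}

\begin{proof}
The first bound is clear. With $\sigma:=\sqrt{1+t}$ we have
\[
 P_te^{-|\cdot|}(y)\lesssim\sigma^{-d}e^{-|y|/(2\sigma)}.
\]
For $t\leq1$ this follows from $e^{-|y-x|}\leq e^{|x|-|y|}$. For $t\geq1$ it follows by convolving the bound $p_t(x)\lesssim\sigma^{-d}e^{-|x|/(2\sigma)}$ with $e^{-|\cdot|}$. Summing over annuli of width $\sigma$ and using Proposition~\ref{prop:step1}~(i), we get $\|P_tg_z\|_\infty\lesssim(1+t)^{(\alpha-d)/2}$. This is integrable because $\alpha<d-2$.
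\end{proof}

\begin{proposition}\label{prop:step2}
Suppose that Assumption~\ref{ass} holds. There are $c_0,T_0>0$ such that, for all $T>T_0$ and $R\geq1$,
\[
 I_T(R)\lesssim e^{-c_0R}\quad\text{if }d\geq4,\qquad I_T(R)\lesssim e^{-c_0R^\alpha}\quad\text{if }d=3 .
\]
\end{proposition}

\begin{proof}
Let $\lambda:=C_0+2$, and let $N$ be a large integer, to be chosen below. By Assumption~\ref{ass}, $\ell(S_1,\delta)\to0$ almost everywhere for the finite measure $\N_0(\cdot\,,X_1\neq0)$. Hence there are $\delta_m\downarrow0$ with
\[
 \N_0(\ell(S_1,\delta_m)>1/m)\leq2^{-m}/N,\qquad m\geq1 .
\]
Call a compact set $F$ \emph{good} if $\ell(F,\delta_m)\leq1/m$ for all $m$. This property is invariant under translations. By Lemma~\ref{lem:union} and induction, $\ell(\cdot,\delta)\to0$ uniformly over all unions of at most $N$ good sets. We fix $\delta=\delta(N)\leq1$ such that $\ell(\cdot,\delta)<1$ for all these unions.

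Define the weight $w(F):=1/N$ if $F$ is good and $w(F):=1$ otherwise. Then
\begin{equation}\label{eq:weight}
 \N_0[w(S_1)^2;X_1\neq0]\leq3/N .
\end{equation}
Sets of total weight less than one are all good, and there are fewer than $N$ of them. Their union therefore satisfies $\ell(\cdot,\delta)<1$.

Let $T>1$, and decompose $S_T$ into clusters $F$ of age one. For $z\in\mathcal Z_n$ put
\[
 n_z(F):=\#\{i:F\cap B(z_i,b_d)\neq\emptyset\},\qquad \Sigma_z:=\sum_Fw(F)\,n_z(F).
\]
Let $D_n$ be the event that $S_T$ contains a $\delta$-chain from $B(0,1)$ to the complement of $B(0,r_n+1)$. On $D_n$, take $z$ as in Proposition~\ref{prop:step1}~(ii). The clusters meeting $B(z_i,b_d)$ then have total weight at least one for every $i$. Thus
\begin{equation}\label{eq:cover}
 D_n\subset\bigcup_{z\in\mathcal Z_n}\{\Sigma_z\geq2^n\}.
\end{equation}

By the exponential formula for Poisson measures,
\[
 \bN[e^{\lambda\Sigma_z}-1]=\bN[e^{X_{T-1}(f_z)}-1],\qquad
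 f_z(y):=\N_y\big[e^{\lambda w(S_1)n_z(S_1)}-1\big].
\]
Let $\rho$ be the largest distance of a point of a cluster from its root $y$. Then $n_z\leq C_0(\rho+b_d)^\alpha$ by Proposition~\ref{prop:step1}~(i). Also $n_z\leq e^{\rho+b_d}g_z(y)$, because each index counted by $n_z$ satisfies $|y-z_i|\leq\rho+b_d$. Using $e^x-1\leq xe^x$ and $w\leq1$, we obtain $f_z\leq\eta_Ng_z$ with
\[
 \eta_N:=\lambda\,\N_0\Big[w(S_1)\exp\big(\lambda C_0(\rho+b_d)^\alpha+\rho+b_d\big);X_1\neq0\Big].
\]
Since $\alpha<2$, the exponential is square integrable by Lemma~\ref{lem:facts}~(iii). The Cauchy--Schwarz inequality and~\eqref{eq:weight} give $\eta_N\to0$ as $N\to\infty$.

By Lemma~\ref{lem:green}, we can now fix $N$, and with it $\delta$, such that Lemma~\ref{lem:facts}~(iv) applies to $f_z$ for all $n$ and $z$. This gives $\bN[e^{\lambda\Sigma_z}-1]\lesssim2^n$. From~\eqref{eq:cover} we conclude that, uniformly in $T>1$,
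\[
 \bN(D_n)\lesssim e^{C_02^n}\frac{2^n}{e^{\lambda2^n}-1}\lesssim e^{-2^n}.
\]
Rescaling space by $1/\delta$ yields $I_T(R)\lesssim e^{-2^n}$ whenever $T>\delta^{-2}$ and $\delta R\geq r_n+1$. The claim follows for large $R$, since $r_n\leq2^{n+1}$ for $d\geq4$ and $r_n=2^{n/\alpha}$ for $d=3$. For bounded $R$, note that $I_T(R)$ is at most the $\bN$-integral of the number of clusters of age one meeting $B(0,1)$. This equals $\bN(S_1\cap B(0,1)\neq\emptyset)$, which is finite by Lemma~\ref{lem:facts}~(iii).
\end{proof}

\section{Step~3: Reduction to young clusters}\label{sec:step3}

From now on $d\geq4$. A chain may use several families whose common ancestor lived very long ago. We show that this brings no gain on the exponential scale. By induction, the kernels $k_j^t$ in~\eqref{eq:moments} are strictly positive and nondecreasing in $t$. We denote their limits by $k_j^\infty$.

\begin{lemma}\label{lem:moments}
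For each $j\geq1$ there is a constant $C_j$ such that $k_j^\infty\leq C_jk_j^{L^2}$ on $B(0,L)^j$ for all $L>0$.
\end{lemma}

\begin{proof}
Since $k_j^{L^2t}(Lx)=L^{(2-d)(j-1)}k_j^t(x)$, we may take $L=1$. We prove by induction on $j$ that, for each $\tau>0$, there is $K>0$ with
\begin{equation}\label{eq:induction}
 k_j^\infty(x)\lesssim e^{K|x|^2}k_j^\tau(x),\qquad x\in(\R^d)^j .
\end{equation}
This is trivial for $j=1$. Let $j\geq2$, let $K'$ be the constant for $j-1$ and $\tau/2$, and put $s_0:=\min(\tau/4,1/(8K'))$. We split the time integral in~\eqref{eq:moments}, with $t=\infty$, at $s_0$.

For $s\leq s_0$, the inequality $|y|^2\leq2|x|^2+2|x-\iota_{il}y|^2$ gives
\[
 e^{K'|y|^2}p_s(x-\iota_{il}y)\lesssim e^{2K'|x|^2}p_{2s}(x-\iota_{il}y).
\]
We apply the induction hypothesis and use $k_{j-1}^{\tau/2}\leq k_{j-1}^{\tau-2s}$. The contribution of $s\leq s_0$ is then $\lesssim e^{2K'|x|^2}k_j^\tau(x)$.

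For $s\geq s_0$, the integral $\int_0^\infty\|P_up_s\|_\infty\dd u$ is uniformly bounded. Lemma~\ref{lem:facts}~(iv), applied to a fixed small multiple of $p_s$, shows that $\bN[X_t(p_s)^{j-1}]\lesssim1$ uniformly in $t>0$ and $s\geq s_0$. We bound the factor $p_s(x_l-y_i)$ by $s^{-d/2}$. By H\"older's inequality and translation invariance,
\[
 \int p_s(x-\iota_{il}y)k_{j-1}^\infty(y)\dd y
 \leq s^{-d/2}\sup_{t>0}\bN\Big[\prod_{m\neq l}X_t\big(p_s(x_m-\cdot)\big)\Big]\lesssim s^{-d/2}.
\]
The contribution of $s\geq s_0$ is thus bounded by a constant. On the other hand, restricting~\eqref{eq:moments} to $s\in[\tau/4,\tau/2]$ and $|y|\leq1$ gives $k_j^\tau(x)\gtrsim e^{-4|x|^2/\tau}$. This proves~\eqref{eq:induction}.
\end{proof}

\begin{proposition}\label{prop:step3}
Let $\eta,M>0$. There is a constant $C$ such that, for all large $R$ and $L:=e^{\eta R}$,
\[
 \sup_{T>L}I_T(R)\leq C\,I_{L^2+L}(R)+e^{-MR}.
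\]
\end{proposition}

\begin{proof}
Let $B:=B(0,R+1)$. The property $F\in A(R)$ is increasing in $F$ and depends only on $F\cap B$. For $T>L$, decompose $S_T$ into clusters of age $L$, and let $H_T$ be the number of those meeting $B$.

Put $v_t(y):=\N_y(S_t\cap B\neq\emptyset)$. Lemma~\ref{lem:facts}~(iii) gives $\int v_1\dd y\lesssim R^d$, and the Markov property gives $v_L\leq P_{L-1}v_1$. Hence
\[
 \int v_L\dd y\lesssim R^d,\qquad \int_0^\infty\|P_sv_L\|_\infty\dd s\lesssim R^dL^{1-d/2}\leq R^d/L .
\]
For large $R$, Lemma~\ref{lem:facts}~(iv) therefore applies to $\sqrt L\,v_L$, and
\[
 \bN\big[(1+\sqrt L)^{H_T}-1\big]=\bN\big[e^{\sqrt LX_{T-L}(v_L)}-1\big]\lesssim\sqrt L\,R^d .
\]
Fix an integer $J>2(M+1)/\eta$. It follows that, uniformly in $T>L$,
\begin{equation}\label{eq:many}
 \bN[2^{H_T};H_T>J]\lesssim(2/\sqrt L)^{J+1}\sqrt L\,R^d\lesssim e^{-(M+1)R}.
\end{equation}
Next, consider the event that a cluster rooted outside $B(0,L)$ meets $B$. By Lemma~\ref{lem:facts}~(iii) and scaling, its $\bN$-measure is at most
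\begin{equation}\label{eq:far}
 \int_{|y|\geq L}v_L(y)\dd y\lesssim\int_{|y|\geq L}e^{-|y|^2/(16L)}\dd y\lesssim e^{-(M+1)R}.
\end{equation}

For $y\in B(0,L)^j$, define
\[
 F_j(y):=\frac1{j!}\,(\N_{y_1}\otimes\dots\otimes\N_{y_j})
 \Big(S_L^i\cap B\neq\emptyset\text{ for all }i,\ \bigcup_{i\leq j}S_L^i\in A(R)\Big),
\]
and put $F_j:=0$ elsewhere. Count the sets of $j$ clusters which are rooted in $B(0,L)$, all meet $B$, and have their union in $A(R)$. By the Poisson factorial moment formula and Lemma~\ref{lem:facts}~(v), this number has $\bN$-integral $\int F_jk_j^{T-L}\dd y$. Using \eqref{eq:many}, \eqref{eq:far} and then Lemma~\ref{lem:moments}, we obtain
\[
 I_T(R)\lesssim\sum_{j=1}^J\int F_jk_j^{T-L}\dd y+e^{-(M+1)R}
 \lesssim\sum_{j=1}^J\int F_jk_j^{L^2}\dd y+e^{-(M+1)R}.
\]
The last sum counts the same sets of clusters at time $T':=L^2+L$. There are at most $2^{H_{T'}}$ of them, and there are none unless $S_{T'}\in A(R)$. The sum is therefore at most
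\[
 2^JI_{T'}(R)+\bN[2^{H_{T'}};H_{T'}>J].
\]
Another application of~\eqref{eq:many} completes the proof.
\end{proof}

\section{Step~4: Concatenation of chains}\label{sec:step4}

To join chains from independent clusters, we need mass near prescribed roots. The next lemma shows that the cost per root is only polynomial in their spacing.

\begin{lemma}\label{lem:spread}
There are $m,C_1>0$ such that, for every integer $k\geq1$ and every $u\in\R^d$ with $|u|\geq1/2$, there is $t\in[k^2|u|^2,12k^2|u|^2]$ with
\[
 \N_0\big(X_t(B(iu,1/4))\geq m\text{ for }i=0,\dots,k-1\big)\geq(2+|u|)^{-C_1k}.
\]
\end{lemma}

\begin{proof}
Choose $m_0>0$ such that $\N_0(X_1([0,1)^d)\geq m_0)>0$. We claim that there is $p\in(0,1)$ with the following property. If a cube of side $r$ carries mass at least $m_0r^2$, then, with probability at least $p$, the descendants of this mass after time $r^2$ give mass at least $m_0r^2/4$ to each of its $2^d$ dyadic children.

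By scaling, let $r=1$. For a child $Q'$ and a point $y$ of the cube, $\N_y[X_1(Q')]\geq c_1$ with $c_1=c_1(d)>0$. Lemma~\ref{lem:facts}~(i) and the Cauchy--Schwarz inequality yield
\[
 c_1\leq c_1/2+\N_y(X_1(Q')\geq c_1/4)^{1/2}.
\]
Assign to each cluster an independent, uniformly chosen child. For each child, count the clusters assigned to it which give it mass at least $c_1/4$. These counts are independent Poisson variables with means at least $2^{-d}m_0c_1^2/4$. They all exceed $m_0/c_1$ with a probability that is bounded below, and the claim follows.

By rotation invariance, we may assume that $u$ points along the positive first axis. Put $a_j:=2^j/(4\sqrt d)$, and call $a_j(x+[0,1)^d)$, $x\in\Z^d$, a cube of level $j$. Let $n$ be minimal with $a_n>k|u|$, so that $a_n\leq2k|u|$. Mark the cubes of levels $0,\dots,n$ which contain one of the points $iu$, $0\leq i<k$. Their number $K$ satisfies
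\[
 K\leq\sum_{j=0}^n\min(k,1+k|u|/a_j)\lesssim k\log(2+|u|).
\]
The only marked cube of level $n$ is $[0,a_n)^d$. By scaling, it carries mass at least $m_0a_n^2$ at time $a_n^2$ on an event of $\N_0$-measure $\gtrsim a_n^{-2}$.

We now apply the claim to the marked cubes of levels $n,n-1,\dots,1$ in turn. Disjoint cubes evolve independently by the branching property. Put $t:=a_n^2+\sum_{j=1}^na_j^2\in[a_n^2,3a_n^2]$. On an event of measure $\gtrsim a_n^{-2}p^K$, every marked cube of level zero carries mass at least $m:=m_0a_0^2$ at time $t$. The cube of level zero containing $iu$ lies in $B(iu,1/4)$, which proves the lemma.
\end{proof}

We can now establish the lower bound used in Section~\ref{sec:proof}.

\begin{proposition}\label{prop:step4}
The rate $\theta$ in~\eqref{eq:theta} is finite. For every $\theta_+>\theta$ and all large $R$, there is $T(R)\in(0,R^3]$ such that
\[
 \N_0(\ell(S_{T(R)},1)>R)\geq e^{-\theta_+R}.
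\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:spread} with $|u|=1/2$ and $k=\lceil2R+4\rceil$. On the event considered there, points of $S_t$ in consecutive balls form a $1$-chain, so $\ell(S_t,1)>R+1$. Since $t\geq R$, inequality~\eqref{eq:ell-I} shows that $\theta<\infty$.

Let $\eta\in(0,1)$. By~\eqref{eq:theta} and Proposition~\ref{prop:step3} with $M=\theta+2$, there are arbitrarily large $R_1$ and times $T_1\in[R_1,e^{3\eta R_1}]$ such that
\[
 I_{T_1}(R_1)\geq e^{-(\theta+2\eta)R_1}.
\]
As in~\eqref{eq:far}, roots outside $B(0,e^{3\eta R_1})$ contribute at most half of this amount when $R_1$ is large. Hence some $x\in\R^d$ satisfies
\[
 \N_x(S_{T_1}\in A(R_1))\gtrsim e^{-(\theta+(3d+2)\eta)R_1}.
\]
Stop the chain at its first point outside $B(0,R_1)$. Cover $B(0,1)$ and $B(0,R_1+1)\setminus B(0,R_1)$ by $O(R_1^d)$ balls of radius $1/4$ centred in these sets. By the pigeonhole principle, for large $R_1$ there are $y,u\in\R^d$ with $R_1-1\leq|u|\leq R_1+2$ and
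\[
 q:=\N_x\big(S_{T_1}\text{ contains a $1$-chain from }B(y,\tfrac14)\text{ to }B(y+u,\tfrac14)\big)
 \geq e^{-(\theta+(3d+3)\eta)R_1}.
\]

Put $B_i:=B(y-x+iu,1/2)$. By translation, for every root $x'\in B(iu,1/4)$, the clusters of age $T_1$ containing a $1$-chain from $B_i$ to $B_{i+1}$ have $\N_{x'}$-measure at least $q$. Given $k\geq1$, take the time $t$ and the event from Lemma~\ref{lem:spread}. The balls $B(iu,1/4)$ are disjoint. On that event, the conditional probability that each of them produces such a cluster is therefore at least $(1-e^{-mq})^k$.

Any two points of $B_i$ are at distance less than one, so the $k$ chains join into a single $1$-chain. Since $q\leq2$, we have $1-e^{-mq}\gtrsim q$. For large $R_1$ and all $k\geq1$ we obtain
\begin{align*}
 \N_0\big(\ell(S_{t+T_1},1)>k(R_1-1)-1\big)
 &\geq\big((R_1+4)^{-C_1}(1-e^{-mq})\big)^k\\
 &\geq e^{-(\theta+(3d+4)\eta)R_1k}.
\end{align*}
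Finally, fix $\eta$ so small and then $R_1$ so large that
\[
 \big(\theta+(3d+4)\eta\big)\frac{R_1}{R_1-1}<\theta_+ .
\]
For large $R$, take $k:=\lceil(R+1)/(R_1-1)\rceil$ and $T(R):=t+T_1$. Then $T(R)=O(R^2)$, and the claimed bound follows.
\end{proof}

\end{document}
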